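\documentclass[letterpaper,leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ls}{\lesssim}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Collisionless Limit of the Lattice NLS in Thermal Equilibrium}
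\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discrete cubic NLS on $\Z$ with white noise data is collisionless on the time scale of its continuum limit and beyond: the fluctuations of its wave spectrum converge to solutions of the free transport equation. This time scale is also the kinetic one. The linearized wave kinetic equation, whose collision operator does not vanish, therefore fails for this model.
\end{abstract}

\keywords{lattice model, thermal equilibrium, almost conservation law, wave kinetic equation, nonlinear Schr\"odinger equation.}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A weakly nonlinear lattice has two classical effective descriptions. A few coherent wave trains obey a dispersive equation on the line. A thermal state, in which every frequency is excited, is expected to obey a kinetic equation. We study the second regime for the cubic discrete nonlinear Schr\"odinger equation
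\begin{equation}\label{DNLS}\tag{DNLS}
\ui\partial_t u_n=-(u_{n+1}-2u_n+u_{n-1})\pm2|u_n|^2u_n,\qquad n\in\Z,
\end{equation}
with either sign of the nonlinearity.

In the first regime, Ouyang \cite{Ou} considered data
\begin{equation}\label{double}
u_n(0)=h\psi_0(hn)+(-1)^nh\phi_0(hn),\qquad 0<h\ll1,
\end{equation}
with frequency-truncated $L^2$ profiles, and proved that over times of order $h^{-2}$ the two components obey a coupled system of cubic NLS. For the integrable Ablowitz--Ladik lattice the two equations decouple \cite{KOVW}. Both works point toward thermal equilibrium, where $\psi_0$ and $\phi_0$ are white noises. In that setting Angelopoulos, Killip and Visan \cite{AKV} raised the question of how the high lattice frequencies affect the dynamics. For the continuum equation on the circle, a flow on white noise was recently constructed in \cite{De} by means of complete integrability, a tool that is not available for \eqref{DNLS}.

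In equilibrium, the coupling between the frequencies $0$ and $\pi$ found in \cite{Ou} is present between every frequency $\theta$ and its partner $\pi-\theta$. These pairs carry nontrivial four-wave resonances, and the continuum time $h^{-2}$ is exactly the kinetic time. Wave kinetic theory thus predicts that a fixed fraction of the mass is exchanged between distant lattice frequencies in each unit of continuum time. Our goal is to show that this does not happen, and to identify the limit that occurs instead.

\subsection{Problem Formulation}

\subsubsection{Initial Data}
Let $\psi_0,\phi_0$ in \eqref{double} be independent complex white noises, cut off sharply to frequencies $|\xi|<\frac{\pi}{2h}$. Then $u_n(0)=h^{1/2}v_n(0)$, where the $v_n(0)$ are independent standard complex Gaussians. Their joint law $\mu$ is the Gibbs state at infinite temperature. Setting
\[
\lambda:=\pm2h,\qquad u_n(t)=h^{\frac12}e^{-2\ui(1+\lambda)t}v_n(t),
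\]
turns \eqref{DNLS} into
\begin{equation}\label{veq}
\ui\partial_tv_n=-(v_{n+1}+v_{n-1})+\lambda\big(|v_n|^2-2\big)v_n .
\end{equation}
This equation has a global flow that preserves $\mu$ (Proposition~\ref{P:flow}). Its dispersion relation is $\omega(\theta):=-2\cos\theta$, with $\theta\in\T:=\R/2\pi\Z$.

\subsubsection{Fluctuation Field}
Given a length $L\ge1$ and a test function $f(x,\theta)$ in $\X:=L^2_\theta(\T;H^1_x(\R))$, define
\begin{equation}\label{W}
W^L_t(f):=L^{-\frac12}\sum_{m,n\in\Z}\Big(\int_\T f\big(\tfrac mL,\theta\big)e^{\ui(m-n)\theta}\,\tfrac{\ud\theta}{2\pi}\Big)\big(\overline{v_m(t)}\,v_n(t)-\delta_{mn}\big).
\end{equation}
This is the centered Wigner function. It measures the fluctuation of the mass at position $Lx$ and frequency $\theta$. Sharp cutoffs in $\theta$ are allowed, so the local masses of the low- and high-frequency components of \cite{Ou} are of this form. Free transport is the group
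\[
(e^{\tau\TT}f)(x,\theta)=f(x+2\tau\sin\theta,\theta),\qquad \TT:=2\sin\theta\,\partial_x .
\]
We write $\langle f,g\rangle:=\iint f\bar g\,\ud x\frac{\ud\theta}{2\pi}$.

\subsubsection{The Kinetic Prediction}
If $\theta_1+\theta_2=\theta_3+\theta_4$, then
\[
\omega(\theta_1)+\omega(\theta_2)-\omega(\theta_3)-\omega(\theta_4)=8\cos\tfrac{\theta_1+\theta_2}2\,\sin\tfrac{\theta_1-\theta_3}2\,\sin\tfrac{\theta_1-\theta_4}2 .
\]
The two sine factors give trivial resonances. The cosine gives the collisions $(\theta,\pi-\theta)\to(\theta',\pi-\theta')$. The corresponding kinetic equation is used for \eqref{DNLS} in \cite{On}, and for the Hubbard and Bose--Hubbard chains in \cite{FMS1,FMS2}. Its linearization about white noise is $\partial_t\varphi=-\lambda^2\mathcal C\varphi$, where
\[
(\mathcal C\varphi)(\theta):=\int_\T\frac{\varphi^\sharp(\theta)-\varphi^\sharp(\theta')}{|\sin\theta-\sin\theta'|}\,\frac{\ud\theta'}{2\pi},\qquad \varphi^\sharp(\theta):=\varphi(\theta)+\varphi(\pi-\theta).
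\]
The quadratic form of $\mathcal C$ is
\[
\mathcal E(\varphi):=\frac14\iint_{\T^2}\frac{|\varphi^\sharp(\theta)-\varphi^\sharp(\theta')|^2}{|\sin\theta-\sin\theta'|}\,\frac{\ud\theta\,\ud\theta'}{4\pi^2},
\]
which is positive unless $\varphi^\sharp$ is constant. With $L=\lambda^{-2}$, kinetic theory predicts
\begin{equation}\label{prediction}
\E\big[W^L_{\tau L}(f)\overline{W^L_0(g)}\big]\longrightarrow\big\langle e^{\tau(\TT-\mathcal C)}f,g\big\rangle\qquad\text{as }h\to0,\quad\tau>0.
\end{equation}

\subsection{Main Result}

Throughout, $\Lambda:=\log\frac1h$.

\begin{theorem}\label{T:main}
Fix $f,g\in\X$ and $T>0$, and let $L=L(h)\to\infty$ at an arbitrary rate as $h\to0$. Then, uniformly for
\begin{equation}\label{times}
|t|\le T\min\big\{L,\;h^{-\frac{25}{12}}\Lambda^{-2}\big\},
\end{equation}
we have
\begin{equation}\label{main1}
\E\big|W_t^L(f)-W_0^L\big(e^{\frac tL\TT}f\big)\big|^2\longrightarrow0
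\end{equation}
and
\begin{equation}\label{main2}
\E\big[W_t^L(f)\overline{W^L_0(g)}\big]-\big\langle e^{\frac tL\TT}f,g\big\rangle\longrightarrow0 .
\end{equation}
In particular, the limit on the kinetic scale $L=\lambda^{-2}$ is free transport for all kinetic times, and \eqref{prediction} is false.
\end{theorem}

The collisions described by $\mathcal C$ do begin, at exactly the predicted rate, but they stop at times of order $h^{-1}$. To state this, fix $\chi\in\mathscr S(\R)$ with $\|\chi\|_{L^2}=1$. For a trigonometric polynomial $\varphi$, let
\[
V_\varphi(t):=\limsup_{L\to\infty}\E\big|W_t^L(\chi\varphi)-W_0^L(\chi\varphi)\big|^2
\]
be the mean square change, per site, of the mass weighted by $\varphi(\theta)$. Let $\Pi$ be the orthogonal projection onto the constants in $L^2(\T,\frac{\ud k}{2\pi})$.

\begin{theorem}\label{T:sat}
Let $\varphi$ be a trigonometric polynomial.
\begin{enumerate}
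\item[(i)] If $t\to\infty$ and $ht\to0$, then $V_\varphi(t)/(2\lambda^2t)\to\mathcal E(\varphi)$.
\item[(ii)] For fixed $s>0$, as $h\to0$,
\[
\frac1{2h}V_\varphi\Big(\frac s{2h}\Big)\longrightarrow\Gamma_\varphi(s):=\frac1{8\pi}\int_\R\Big\|\big[e^{\ui s(2p\cos k+2\Pi)},\,\varphi^\sharp(\tfrac\pi2+k)\big]\Big\|_{\HS}^2\,\ud p .
\]
The function $\Gamma_\varphi$ is bounded. For the mass current $\varphi=\sin\theta$, it tends to $1$ as $s\to\infty$.
\item[(iii)] For all $t$ and all small $h$, we have $V_\varphi(t)\le C_\varphi\big(h+t^2h^{\frac{25}6}\Lambda^3\big)$.
\end{enumerate}
\end{theorem}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}
\item Kinetic predictions have been confirmed for equilibrium field correlations of the lattice NLS in dimensions $d\ge4$ \cite{LS}, and for the continuum NLS in dimensions $d\geq3$ \cite{DH}. For one-dimensional chains, the derivations known to us stop short of the kinetic time; see \cite{VW} and the survey \cite{GLM}. The adiabatic invariants of \cite{MBC,GMMP} for the FPUT chain at inverse temperature $\beta$ persist for times up to order $\beta$, against a kinetic time $\beta^2$. We know of no earlier result that determines the evolution of the whole spectrum at the kinetic time for a non-integrable chain with nontrivial resonances.
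\item Thermalization, which is seen in the simulations of \cite{On}, is not excluded. It cannot occur at the kinetic rate near white noise. The exponent $\frac{25}{12}$ is presumably not optimal; what matters is that it exceeds $2$.
\item The theorems concern the distribution of mass. We do not construct a continuum limit for the two complex fields of \cite{Ou} in equilibrium. We also do not treat finite temperature or other dispersion relations.
\end{enumerate}
\end{remark}

For $\mathcal E(\varphi)>0$, the comparison with kinetic theory can be summarized as follows:
\[
\begin{array}{c|c|c}
\text{time}&V_\varphi(t)\text{ in kinetic theory}&V_\varphi(t)\text{ for \eqref{DNLS}}\\ \hline
1\ll t\ll h^{-1}&8h^2t\,\mathcal E(\varphi)&8h^2t\,\mathcal E(\varphi)\\
t\simeq h^{-1}&8h^2t\,\mathcal E(\varphi)&2h\,\Gamma_\varphi(2ht)\\
t\simeq h^{-2}&\text{of order }1&O(h^{1/6}\Lambda^3)
\end{array}
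\]

\subsection{Method}

As in \cite{Ou}, the main step is an almost conservation law for frequency-weighted mass. Since $\mu$ is invariant, it suffices to find a small correction after which the time derivative is $o(h^2)$ in $L^2(\mu)$. This use of an invariant measure follows \cite{CM,MBC,GMMP}. We organize the corrections by Wiener chaos, as is done for stochastic equations in \cite{GP} and for NLS in \cite{De}.

The usual normal form fails because of the divisor $\cos\frac P2$, where $P=\theta_1+\theta_2$. When $|P-\pi|\ls h$, the kinetic energy of a pair of waves is $O(h)$, so their interaction is not a perturbation. The collision rate at time $t$ comes from $|P-\pi|\ls1/t$, which explains why it is correct only for $t\ll h^{-1}$. We therefore solve the homological equation with the exact two-body Bose--Hubbard Hamiltonian. This gives a correction of size $h^{1/2}$ and no resonant remainder (Section~\ref{S:two}). The flat band at $P=\pi$ and the two-body spectrum are well known in physics \cite{Ya,VP}, as is the idea of renormalizing the interaction in a kinetic equation \cite{RF}.

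The next remainder has size $h^{3/2}$. Averaging it over the time $h^{-1}$ allowed by perturbation theory gives at best $h^2$, which is not enough. We average over the longer time $h^{-4/3}$, using the full three-body Hamiltonian (Section~\ref{S:three}). That Hamiltonian is not solvable. However, the remainder is a sum of rank-one operators, so its spectral measure is a convolution of two three-body spectral measures. A crude bound suffices for one factor. The other describes a nearly resonant pair and a spectator, and can be estimated explicitly.

\section{Preliminaries}

\subsection{Notation and Convention}

We assume that $h$ is small. Constants implicit in $\ls$ and $O(\cdot)$ are independent of $h$, $L$ and $t$. They may depend on the test functions and on the order of the kernels, which never exceeds five. For random variables, $O(\cdot)$ refers to the norm of $L^2(\mu)$.

On $\ell^2(\Z^n)$, let $H_n^0$ be the Fourier multiplier with symbol $\sum_j\omega(k_j)$, and let $\Pi_{ij}$ be multiplication by $\one_{x_i=x_j}$. The $n$-body Bose--Hubbard Hamiltonian is
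\[
H_n:=H^0_n+2\lambda\sum_{i<j}\Pi_{ij}.
\]

\subsection{Kernels and Norms}

A \emph{kernel of order $n$} is a function $F(\bx,\by)$ on $\Z^n\times\Z^n$, which we also regard as a matrix. We write $\|F\|$ for its $\ell^2$ norm, and $\Sym F$ for its average over separate permutations of $\bx$ and of $\by$. Let $\K_n$ be the Hilbert space of kernels that are invariant under simultaneous translation of all $2n$ variables, with norm
\[
\|F\|_\K^2:=\sum_{\bx,\by:\ x_1=0}|F(\bx,\by)|^2 .
\]
Pinning any other variable gives the same norm. For $F\in\K_n$, put
\[
\widehat F(\bk,\bk'):=\sum_{\bx,\by:\ x_1=0}F(\bx,\by)e^{-\ui\bk\cdot\bx+\ui\bk'\cdot\by},\qquad \sum k_j=\sum k_j' .
\]
Equip $\T^n_P:=\{\bk:\sum k_j=P\}$ with its invariant probability measure. The restriction of $\widehat F$ to $\T^n_P\times\T^n_P$ is the integral kernel of an operator $F(P)$ on $L^2(\T_P^n)$, and
\[
\|F\|_\K^2=\int_\T\|F(P)\|_{\HS}^2\,\tfrac{\ud P}{2\pi}.
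\]
The operator $H_n$ acts on each fiber $L^2(\T^n_P)$ as an operator $H_n(P)$. There $\Pi_{ij}$ averages over $(k_i,k_j)$, with $k_i+k_j$ and the other variables held fixed.

On kernels of order $n$ we define
\begin{align*}
DF&:=[H_n,F],\qquad D_0F:=[H_n^0,F],\\
A_+F&:=\sum_{j=1}^n[\Pi_{j,n+1},F\otimes1]=\sum_{j=1}^n\big(\one_{x_{n+1}=y_{n+1}=x_j}-\one_{x_{n+1}=y_{n+1}=y_j}\big)F,\\
A_-F&:=\sum_{i\ne j}\sum_{l}\big(F|_{x_j=y_l=x_i}-F|_{y_j=x_l=y_i}\big).
\end{align*}
In the last line, the variables $x_j,y_l$ are deleted in the first restriction, and $y_j,x_l$ in the second. Thus $A_\pm$ change the order by $\pm1$, and $A_-=0$ for $n=1$. All these operators are bounded, both on $\ell^2$ kernels and on $\K_n$. The operators $D,D_0$ are self-adjoint, and $\|D-D_0\|\ls h$.

A \emph{branching map} is an isometry $BF=\one_{x_{n+1}=y_{n+1}=z}F$, where $z$ is one of the variables of $F$, followed by any relabeling of $\bx$ and of $\by$. Up to sign, each term of $A_+$ is a branching map, and each term of $A_-$ is the adjoint of one.

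\subsection{Passage Between Invariant and Localized Kernels}

For $\chi\in\mathscr S(\R)$ and $F\in\K_n$, set
\[
\chi_L(m):=L^{-\frac12}\chi(m/L),\qquad F^L:=\chi_L(x_1)F .
\]

\begin{lemma}\label{L:loc}
For $F\in\K_n$ we have $\|F^L\|=\|\chi_L\|_{\ell^2}\|F\|_\K$ and $A_+F^L=(A_+F)^L$. Moreover,
\[
\|DF^L-(DF)^L\|\ls L^{-1}\|F\|_\K,\qquad \|A_-F^L\|\ls\max_B\|B^*F\|_\K ,
\]
where $B$ ranges over the branching maps. If $n=2$, then
\begin{equation}\label{symloc}
\|\Sym(F^L)-(\Sym F)^L\|\ls\big\|\min\{1,|x_1-x_2|/L\}\,F\big\|_\K .
\end{equation}
\end{lemma}

\begin{proof}
The two identities follow from the definitions. Each term of $A_-F^L$ is $B^*F$ multiplied by $\chi_L$ evaluated at one of the remaining variables. Only the hopping in $x_1$ fails to commute with $\chi_L(x_1)$, and only the exchange of $x_1$ and $x_2$ contributes to \eqref{symloc}. These two errors are controlled by $\|\chi_L(\cdot+m)-\chi_L\|_{\ell^2}\ls\min\{1,|m|/L\}$.
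\end{proof}

\subsection{Sublevel and Resolvent Estimates}

For $\theta\in\T$, let $\Omega_\theta(\bk):=\omega(k_1)+\omega(k_2)+\omega(k_3)$ on $\T^3_\theta$.

\begin{lemma}\label{L:sub}
For $0<\eta\le1$, uniformly in $E\in\R$ and $\theta\in\T$,
\[
\big|\{\bk\in\T^3_\theta:|\Omega_\theta(\bk)-E|\le\eta\}\big|\ls\frac{\eta\log(2/\eta)}{|\cos\theta|+\eta^{1/3}} .
\]
\end{lemma}

\begin{proof}
Put $b:=|\cos\theta|+\eta^{1/3}$ and $\sigma(\bk):=\max_{i,j}|\sin k_i-\sin k_j|$. We claim that if $\sigma\ge\eta^{2/3}$ and $\sigma(\bk)\le\sigma$, then each $k_j$ lies within $O(\sigma/b)$ of a set of at most five points that depends only on $\theta$.

By symmetry take $j=3$. For $i=1,2$, let $d_i\le d_i'$ be the distances on $\T$ from $k_i$ to the two points $k_3$ and $\pi-k_3$. Then $d_id_i'\simeq|\sin k_i-\sin k_3|\le\sigma$ and $d_i'\gtrsim|\cos k_3|$. Hence
\[
d_i\ls\frac{\sigma}{|\cos k_3|+\sigma^{1/2}} .
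\]
The sum $\theta=k_1+k_2+k_3$ lies within $d_1+d_2$ of one of $3k_3$, $\pi+k_3$, $-k_3$. This gives $b\ls|\cos k_3|+\sigma^{1/2}$, so that $d_i\ls\sigma/b$, and the claim follows.

Let $\sigma_0:=(\eta b)^{1/2}\ge\eta^{2/3}$. By the claim, the region $\sigma(\bk)\le\sigma_0$ has measure $O(\sigma_0^2/b^2)=O(\eta/b)$. Now consider a dyadic region $\sigma/2<\sigma(\bk)\le\sigma$ with $\sigma\ge\sigma_0$, on which, say, $|\sin k_1-\sin k_2|>\sigma/2$. For fixed $k_3$, the function $k_1\mapsto\Omega_\theta$ is a trigonometric polynomial of degree one with derivative $2(\sin k_1-\sin k_2)$. The admissible $k_1$ therefore have measure $O(\eta/\sigma)$. The admissible $k_3$ have measure $O(\sigma/b)$ by the claim. Each of the $O(\log(2/\eta))$ dyadic regions thus contributes $O(\eta/b)$.
\end{proof}

If $H,H^0$ are self-adjoint and $\|H-H^0\|\ls h$, the resolvent identity gives
\begin{equation}\label{compare}
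\|(H-E-\ui h)^{-1}\Psi\|\ls\|(H^0-E-\ui h)^{-1}\Psi\|\qquad\text{for all }E\in\R.
\end{equation}

\begin{lemma}\label{L:smooth}
Let $R_0:=(D_0-\ui h)^{-1}$, and let $B,B':\K_n\to\K_{n+1}$ be branching maps. Then
\[
\|(D-\ui h)^{-1}B\|+\|B^*R_0\|\ls h^{-\frac23}\Lambda^{\frac12},\qquad \|B^*R_0B'\|\ls h^{-\frac13}\Lambda .
\]
\end{lemma}

\begin{proof}
Suppose that $B$ branches at $x_1$; the other cases are symmetric. Then $\widehat{BF}$ equals $\widehat F$ with its first argument replaced by $\theta=k_1+k_{n+1}-k'_{n+1}$. Fix all arguments of $\widehat F$. Since $-\omega(k)=\omega(\pi-k)$, the symbol of $D_0$ is then a constant plus $\Omega_{\theta+\pi}(k_1,k_{n+1},\pi-k_{n+1}')$. For $r=1,2$, Lemma~\ref{L:sub} and a dyadic decomposition give
\[
\big\||R_0|^{r/2}B\big\|^2\le\sup_{\theta,E}\int_{\T^3_\theta}\frac{\ud\bk}{|\Omega_\theta-E-\ui h|^r}\ls\sum_{j\ge0}(2^jh)^{\frac23-r}\Lambda\ls h^{\frac23-r}\Lambda .
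\]
The first bound follows from $r=2$ and \eqref{compare}. The second follows from $r=1$.
\end{proof}

\section{Invariant Measure and Well-posedness}

We first construct the flow by the standard finite-volume argument; compare \cite{LLL,AKV}.

\begin{proposition}\label{P:flow}
For $\mu$-almost every initial datum, \eqref{veq} has a unique global solution satisfying $\sup_{|t|\le T}|v_n(t)|^2\le C_T\log(2+|n|)$ for every $T$, with $C_T$ depending on the datum. The law of $v(t)$ is $\mu$ for every $t$.
\end{proposition}

\begin{proof}
Let $v^M$ solve \eqref{veq} on $[-M,M]$ with the two boundary bonds removed, the other sites being frozen. This Hamiltonian flow preserves Lebesgue measure and $\sum_{|n|\le M}|v_n|^2$, so it preserves $\mu$. Almost surely $|v_n(0)|^2\le C\log(2+|n|)$. Since $\big|\partial_t|v^M_n|\big|\le|v^M_{n+1}|+|v^M_{n-1}|$, this bound persists on $[-T,T]$ with a new constant, uniformly in $M$.

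Consider two functions with this growth and the same data that solve \eqref{veq} for $|n|<M$. The modulus $d_n$ of their difference obeys $|\partial_td_n|\le d_{n-1}+d_{n+1}+C_T(\log M)\,d_n$ for $|n|<M$. Removing the last term with an integrating factor and iterating, we get
\[
\sup_{|t|\le T}d_n(t)\le M^{C_T'}\frac{(2T)^{M-|n|}}{(M-|n|)!}.
\]
This proves uniqueness and the almost sure convergence of $v^M$. Invariance passes to the limit.
\end{proof}

For an $\ell^2$ kernel $F$ of order $n$, let
\[
I_n^t(F):=\sum_{\bx,\by}F(\bx,\by)\,{:}\,\overline{v_{x_1}(t)}\cdots\overline{v_{x_n}(t)}\,v_{y_1}(t)\cdots v_{y_n}(t)\,{:}\ ,
\]
where the colons denote the Wick product for $\mu$. By invariance and the Wiener isometry,
\begin{equation}\label{iso}
\|I_n^t(F)\|_{L^2(\mu)}=n!\,\|\Sym F\|\le n!\,\|F\|\qquad\text{for all }t.
\end{equation}

\begin{proposition}\label{P:hier}
For every $\ell^2$ kernel $F$ of order $n$, we have in $L^2(\mu)$
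\begin{equation}\label{hier}
\tfrac{\ud}{\ud t}I_n^t(F)=\ui I_n^t(DF)+\ui\lambda I^t_{n+1}(A_+F)+\ui\lambda I^t_{n-1}(A_-F).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{iso} and density, it suffices to prove the integrated identity for finitely supported $F$. At each site let $a=\partial_{\bar v}$ and $b=\partial_v$, with adjoints $a^*=\bar v-b$ and $b^*=v-a$. The operators $a^*,b^*$ insert a factor $\bar v,v$ into a Wick monomial, and $a,b$ remove one. From $[a,a^*]=[b,b^*]=1$ we find
\[
(|v|^2-2)\bar v=b^*(a^*+b)^2+(a^*+b)^2a,\qquad (|v|^2-2)v=a^*(b^*+a)^2+(b^*+a)^2b .
\]
The nonlinear part of the time derivative is therefore $\ui\lambda$ times the sum over sites of
\[
(|v|^2-2)(\bar v\,a-v\,b)=\big(a^{*2}b^*a-b^{*2}a^*b\big)+\big(a^{*2}a^2-b^{*2}b^2\big)+\big(a^*a^2b-b^*b^2a\big).
\]
On kernels, the three brackets act as $A_+$, as $[2\sum_{i<j}\Pi_{ij},\,\cdot\,]$, and as $A_-$. The linear flow is unitary, so it respects Wick ordering and contributes $\ui D_0$.
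\end{proof}

\section{Two-Body Conservation Law}\label{S:two}

For $n=2$ we use the coordinates $P=\pi+p$ with $|p|<\pi$, and $k_1=\frac P2+k$, $k_2=\frac P2-k$ with $k\in\T$. Exchange of the two particles is $k\mapsto-k$, and for $p\ne0$
\[
H_2(P)=4\sin(\tfrac p2)\cos k+2\lambda\Pi=4\sin(\tfrac p2)J_\gamma,\qquad J_\gamma:=\cos k+\gamma\Pi,\qquad\gamma:=\frac{\lambda}{2\sin(p/2)} .
\]
Set
\[
w(p):=\min\{1,h/|p|\}\simeq\min\{1,|\gamma|\},\qquad \mathsf e(p):=4\sqrt{h^2+\sin^2(p/2)} .
\]
For $z\notin[-1,1]$, write $z=\frac12(\zeta+\zeta^{-1})$ with $|\zeta|<1$, and let $G(z):=(z^2-1)^{-1/2}$ be the branch behaving like $1/z$ at infinity. Then
\begin{gather}
(z-\cos k)^{-1}=G\sum_{m\in\Z}\zeta^{|m|}e^{\ui mk},\notag\\
(z-J_\gamma)^{-1}=(z-J_0)^{-1}+\frac{\gamma}{1-\gamma G}\,(z-J_0)^{-1}\Pi\,(z-J_0)^{-1}.\label{krein}
\end{gather}

\begin{lemma}\label{L:spec}
Let $\xi=\sum\xi_me^{\ui mk}$ with $\sum|\xi_m|\le1$. The spectral measure of $\xi$ for $H_2(P)$ is bounded by a constant times the sum of two measures: the image of $\ud k$ under $k\mapsto4\sin(\frac p2)\cos k$, and an atom of mass $w(p)$ at $\sgn(\lambda)\mathsf e(p)$.
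\end{lemma}

\begin{proof}
By \eqref{krein}, the matrix of $(z-J_\gamma)^{-1}$ in the basis $e^{\ui mk}$ is
\[
G\Big(\zeta^{|m-m'|}+\frac{\gamma G}{1-\gamma G}\,\zeta^{|m|+|m'|}\Big).
\]
At $s\in(-1,1)$ the boundary value of $G$ is purely imaginary, so these entries are bounded by $2(1-s^2)^{-1/2}$. The spectral measure for $J_\gamma$ on $(-1,1)$ is thus at most twice the law of $\cos k$. The entries are $O(|z\mp1|^{-1/2})$ near $\pm1$, so there is no atom there. The only pole is $\sgn(\gamma)\sqrt{1+\gamma^2}$, and its residues have modulus at most $|\gamma|/\sqrt{1+\gamma^2}\ls w(p)$. Multiplying the spectrum by $4\sin\frac p2$ gives the claim.
\end{proof}

Fix a trigonometric polynomial $\varphi$. Let $F_1\in\K_1$ be the matrix of the Fourier multiplier $\varphi$, so that
\[
W_t^L(\chi\varphi)=I_1^t(F_1^L),\qquad DF_1=0 .
\]
Put $\Phi_P(k):=\varphi(\frac P2+k)+\varphi(\frac P2-k)$. We have $\Phi_P(k)=Q_P(\cos k)$ for a polynomial $Q_P$ whose degree and coefficients are bounded uniformly in $P$. Moreover,
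\begin{equation}\label{source}
(\Sym A_+F_1)(P)=\tfrac12[\Pi,\Phi_P].
\end{equation}
The next proposition deforms $\Phi_P$ into an exact conserved quantity of the two-body problem.

\begin{proposition}\label{P:two}
There is $F_2=\Sym F_2\in\K_2$ with the following properties.
\begin{enumerate}
\item[(a)] $\Phi_P+4F_2(P)$ commutes with $H_2(P)$. Consequently $DF_2=-\lambda\Sym A_+F_1$.
\item[(b)] The integral kernel of $F_2(P)$ is $\sum_{m,m'}c_{m,m'}(p)e^{\ui(mk-m'k')}$, with $|c_{m,m'}(p)|\ls w(p)2^{-|m|-|m'|}$. In particular, $\|F_2\|_\K+\|(x_1-x_2)F_2\|_\K\ls h^{1/2}$.
\item[(c)] $A_-F_2=0$, and $\|A_-F_2^L\|\ls L^{-1}h^{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define
\[
F_2(P):=\frac14\cdot\frac1{2\pi\ui}\oint Q_P(z)\big[(z-J_\gamma)^{-1}-(z-J_0)^{-1}\big]\,\ud z ,
\]
where the contour is $|z|=2$ if $|\gamma|\le1$, and $|z|=\frac54$ if $|\gamma|>1$. The contour encloses $[-1,1]$ and avoids the eigenvalue of $J_\gamma$, which it leaves outside in the second case. So $\Phi_P+4F_2(P)$ is a function of $J_\gamma$. It follows that $[H_2(P),F_2(P)]=-\frac14[2\lambda\Pi,\Phi_P]$, which with \eqref{source} proves (a).

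By \eqref{krein}, the integral kernel of $F_2(P)$ is
\begin{equation}\label{F2}
\frac1{8\pi\ui}\oint\frac{Q_P(z)}{(z-\cos k)(z-\cos k')}\,\frac{\gamma\,\ud z}{1-\gamma G(z)} .
\end{equation}
It is even in $k$ and in $k'$, so $F_2=\Sym F_2$. On both contours $|\zeta|\le\frac12$. On the first, $|G|\le3^{-1/2}$, so $|\gamma/(1-\gamma G)|\ls|\gamma|$. On the second, $G(z)$ takes no value in $[-1,1]$, since that would require $z^2\ge2$. By compactness, $|\gamma/(1-\gamma G)|=|\gamma^{-1}-G|^{-1}\ls1$ there. This proves the bound on $c_{m,m'}$. The index $m$ corresponds to $x_2-x_1=m$, and $\int w^2\,\ud p\ls h$, so (b) follows.

Since $F_2=\Sym F_2$, we have $(A_-F_2)(x,y)=4F_2(x,x;y,x)-4F_2(x,y;y,y)$. The Fourier transform of this kernel at $\theta$ is
\[
4\iint_{\T^2}\Big[\widehat F_2\big((k_1,k_2),(\theta,k_1+k_2-\theta)\big)-\widehat F_2\big((\theta,k_1+k_2-\theta),(k_1,k_2)\big)\Big]\frac{\ud k_1\ud k_2}{4\pi^2}.
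\]
It vanishes because \eqref{F2} is symmetric under $k\leftrightarrow k'$. With the weight $\chi_L(x_1)$ inserted, the same computation leaves
\[
(A_-F_2^L)(x,y)=2\big(\chi_L(x)-\chi_L(y)\big)F_2(x,y;y,y),
\]
whose norm is $O(L^{-1}\|(x_1-x_2)F_2\|_\K)$. This proves (c).
\end{proof}

\section{Three-Body Estimate}\label{S:three}

The following estimate, at a resolution $K\ll h$, is what carries the argument past the kinetic time.

\begin{proposition}\label{P:three}
Let $K:=h^{4/3}$. Then
\[
K\big\|(D-\ui K)^{-1}A_+F_2\big\|_\K\ls h^{\frac{13}{12}}\Lambda .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Reduction to rank one.}
We have $A_+F_2=[\Pi_{13}+\Pi_{23},F_2\otimes1]$. The norm $\|(D-\ui K)^{-1}X\|_\K$ is unchanged if we relabel the particles or replace $X$ by its adjoint. The bounds of Proposition~\ref{P:two}(b) also hold for $F_2^*$. So it suffices to treat
\[
\Pi_{13}(F_2\otimes1)=\sum_{m\in\Z}X_m,\qquad X_m:=\one_{x_1=x_3=y_3}\,\one_{x_2-x_1=m}\,F_2(x_1,x_2;y_1,y_2).
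\]
Write $k_{1,2}'=\frac{\pi+p}2\pm k'$. Then
\[
\widehat X_m(\bk,\bk')=e^{-\ui mk_2}\cdot e^{\ui m\frac{\pi+p}2}\sum_{m'}c_{m,m'}(p)e^{-\ui m'k'} .
\]
On the fiber of total momentum $\Theta$, this says that
\[
X_m(\Theta)=2^{-|m|}\,|\Psi\rangle\langle\xi|,\qquad\Psi(\bk)=e^{-\ui mk_2},
\]
where the Fourier coefficients of $\xi(p,\cdot)$ have $\ell^1$ norm $O(w(p))$. Here $(p,k')$ serve as coordinates on $\T^3_\Theta$. We will prove, uniformly in $m$ and $\Theta$, that
\begin{equation}\label{fiber}
K^2\big\|(D-\ui K)^{-1}|\Psi\rangle\langle\xi|\big\|_{\HS}^2\ls h^{\frac76}\beta(\Theta),\qquad\beta(\Theta):=\frac{h\Lambda}{|\cos\Theta|+h^{1/3}} .
\end{equation}
Since $\int\beta\,\ud\Theta\ls h\Lambda^2$, integrating in $\Theta$ and summing in $m$ then proves the proposition.

We use the following consequence of the spectral theorem. Let $\alpha$ be the spectral measure of $\Psi$ for $H_3(\Theta)$, and let $\nu$ be that of a vector $\xi'$ for a bounded self-adjoint operator $H'$. The solution of $H_3(\Theta)Y-YH'-\ui KY=|\Psi\rangle\langle\xi'|$ satisfies
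\begin{equation}\label{conv}
K^2\|Y\|_{\HS}^2=\iint\frac{K^2}{(s-s')^2+K^2}\,\ud\alpha(s)\,\ud\nu(s').
\end{equation}

\smallskip
\emph{Step 2: The left factor.}
Since $|\Psi|=1$, its spectral measure for $H_3^0(\Theta)$ is the law of $\Omega_\Theta$. By Lemma~\ref{L:sub}, this law gives mass $O(\beta)$ to every interval of length $h$. So \eqref{compare} yields
\begin{equation}\label{left}
\sup_{E}\int\frac{h^2\,\ud\alpha(s)}{(s-E)^2+h^2}\ls\beta .
\end{equation}
In particular, $\alpha(I)\ls\beta|I|/h$ for every interval $I$ with $|I|\ge h$.

\smallskip
\emph{Step 3: Pairs away from resonance.}
Decompose $\xi=\xi_{\rm far}+\sum_q\xi_q$, where $q=h,2h,4h,\dots$ and $q\le h^{5/6}$. The piece $\xi_h$ is the restriction of $\xi$ to $|p|\le h$, and the other $\xi_q$ are its restrictions to $q/2<|p|\le q$. The remaining piece satisfies
\[
\|\xi_{\rm far}\|^2\ls\int_{|p|\ge h^{5/6}/2}w^2\,\ud p\ls h^{\frac76}.
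\]
Apply \eqref{conv} with $H'=H_3(\Theta)$. As $K\le h$, \eqref{left} shows that $\xi_{\rm far}$ contributes $O(h^{7/6}\beta)$ to the left side of \eqref{fiber}.

\smallskip
\emph{Step 4: A nearly resonant pair and a spectator.}
Now take $H':=H_3(\Theta)-2\lambda(\Pi_{13}+\Pi_{23})$. It commutes with multiplication by $p$, and for fixed $p$ it equals $H_2(\pi+p)+\omega(\Theta-\pi-p)$. By Lemma~\ref{L:spec}, the spectral measure $\nu_q$ of $\xi_q$ for $H'$ obeys
\[
\nu_q\ls\Big(\frac hq\Big)^2\Big(\nu^{\rm c}+\frac hq\,\nu^{\rm b}\Big).
\]
Here $\nu^{\rm c}$ and $\nu^{\rm b}$ are the images of $\ud p\,\ud k$ on $[-q,q]\times\T$ and of $\ud p$ on $[-q,q]$ under
\[
4\sin(\tfrac p2)\cos k+\omega(\Theta-\pi-p)\qquad\text{and}\qquad\sgn(\lambda)\mathsf e(p)+\omega(\Theta-\pi-p),
\]
respectively. Both have mass $O(q)$ and are supported within $O(q)$ of $s_0:=\omega(\Theta-\pi)$.

Let $I$ be an interval of length $K$. The preimage under $\cos k$ of an interval of length $\epsilon$ has measure $O(\epsilon^{1/2})$, so
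\[
\nu^{\rm c}(I)\ls\int_{-q}^q\sqrt{K/|p|}\,\ud p\ls\sqrt{qK}.
\]
For $|p|\le q$ and $h\le q\le h^{5/6}$, direct differentiation gives
\[
\mathsf e''(p)=\frac{h^2\cos p-\sin^4(p/2)}{(h^2+\sin^2(p/2))^{3/2}}\gtrsim\frac{h^2}{q^3}\ge h^{-\frac12}.
\]
This dominates $|\omega''|\le2$, and therefore $\nu^{\rm b}(I)\ls\sqrt{Kq^3/h^2}=\frac qh\sqrt{qK}$. Altogether $\nu_q(I)\ls(h/q)^2\sqrt{qK}$.

We use this bound when $|s-s_0|\ls q$. For the other $s$ we use the support and total mass of $\nu_q$, together with $K\le q$. This gives
\[
\int\frac{K^2\,\ud\nu_q(s')}{(s-s')^2+K^2}\ls\Big(\frac hq\Big)^2\sqrt{qK}\;\frac{q^2}{(s-s_0)^2+q^2}.
\]
By Step 2, the last fraction has integral $O(\beta q/h)$ against $\alpha$. Thus the solution $Y_q$ of $H_3(\Theta)Y_q-Y_qH'-\ui KY_q=|\Psi\rangle\langle\xi_q|$ satisfies
\begin{equation}\label{Yq}
K^2\|Y_q\|_{\HS}^2\ls\beta h\sqrt{K/q}.
\end{equation}

\smallskip
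\emph{Step 5: Restoring the spectator's interactions.}
By construction,
\[
(D-\ui K)Y_q=|\Psi\rangle\langle\xi_q|-2\lambda Y_q(\Pi_{13}+\Pi_{23}),\qquad Y_q=Y_q\one_{|p|\le q}.
\]
The projection $\Pi_{13}$ averages over $k_1'$ with $k_2'$ fixed. The condition $|p|\le q$ confines $k_1'$ to an interval of length $2q$. Hence $\|\one_{|p|\le q}\Pi_{13}\|\ls q^{1/2}$, and likewise for $\Pi_{23}$. Since $hq^{1/2}\le h^{17/12}\le K$, we obtain
\[
\big\|(D-\ui K)^{-1}|\Psi\rangle\langle\xi_q|\big\|_{\HS}\ls\big(1+K^{-1}hq^{\frac12}\big)\|Y_q\|_{\HS}\ls\|Y_q\|_{\HS}.
\]
The square roots of the bounds \eqref{Yq} form a geometric series in $q\ge h$, and $h\sqrt{K/h}=h^{7/6}$. Together with Step 3, this proves \eqref{fiber}.
\end{proof}

\section{Almost Conservation Law}

\begin{proposition}\label{P:ACL}
Let $f(x,\theta)=\chi(x)\varphi(\theta)$, where $\chi\in\mathscr S(\R)$ and $\varphi$ is a trigonometric polynomial. For all $L\ge1$ and $t\in\R$,
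\begin{equation}\label{ACL}
W_t^L(f)-W_0^L(f)-\frac1L\int_0^tW_s^L(\TT f)\,\ud s=I_2^0(F_2^L)-I_2^t(F_2^L)+O(\varepsilon),
\end{equation}
where
\[
\varepsilon:=h^{\frac34}\Lambda+|t|\,h^{\frac{25}{12}}\Lambda^{\frac32}+|t|L^{-1}\big(h^{\frac12}+L^{-1}\big).
\]
In particular, the left side of \eqref{ACL} is $O(h^{1/2}+\varepsilon)$.
\end{proposition}

\begin{proof}
Define two further corrections,
\[
F_3:=-\lambda(D-\ui K)^{-1}A_+F_2,\qquad F_4:=-\lambda(D-\ui h)^{-1}A_+F_3 .
\]
By Proposition~\ref{P:three} and Lemma~\ref{L:smooth},
\begin{equation}\label{sizes}
\|F_3\|_\K\ls h^{\frac34}\Lambda,\qquad\|F_4\|_\K\ls h^{\frac13}\Lambda^{\frac12}\|F_3\|_\K\ls h^{\frac{13}{12}}\Lambda^{\frac32}.
\end{equation}
We also need the restrictions of $F_3$. Since $\|D-D_0\|\ls h$ and $K\le h$, its equation can be written as
\[
F_3=-\lambda R_0A_+F_2+R_0Z,\qquad\|Z\|_\K\ls h\|F_3\|_\K .
\]
For every branching map $B$, Lemma~\ref{L:smooth} then gives
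\begin{equation}\label{restr}
\|B^*F_3\|_\K\ls h^{\frac23}\Lambda\|F_2\|_\K+h^{\frac13}\Lambda^{\frac12}\|F_3\|_\K\ls h^{\frac{13}{12}}\Lambda^{\frac32}.
\end{equation}

Let $\mathbf M(t):=\sum_{n=1}^4I_n^t(F_n^L)$. We differentiate $\mathbf M$ using \eqref{hier}, and estimate the terms by \eqref{iso} and Lemma~\ref{L:loc}. For $n=2,3,4$, replacing $DF_n^L$ by $(DF_n)^L$ costs $O(L^{-1}h^{1/2})$. The remaining terms, sorted by order, are as follows.

\emph{Order one.} Taylor expansion of $\chi$ in the commutator $DF_1^L=[H_1,\chi_L]F_1$ gives
\[
\ui I_1^t(DF_1^L)=L^{-1}W_t^L(\TT f)+O(L^{-2}).
\]
The term $\lambda A_-F_2^L$ has norm $O(L^{-1}h^{3/2})$, by Proposition~\ref{P:two}(c).

\emph{Order two.} By Proposition~\ref{P:two}(a), $DF_2+\lambda A_+F_1=\lambda(1-\Sym)A_+F_1$. This kernel has vanishing symmetrization, and $|x_1-x_2|$ is bounded on its support. By \eqref{symloc}, it contributes $O(hL^{-1})$. The term $\lambda A_-F_3^L$ has norm $O(h^{25/12}\Lambda^{3/2})$, by \eqref{restr}.

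\emph{Orders three, four and five.} The kernels are the localizations of
\[
DF_3+\lambda A_+F_2=\ui KF_3,\qquad DF_4+\lambda A_+F_3=\ui hF_4,\qquad\lambda A_+F_4,
\]
together with $\lambda A_-F_4^L$. By \eqref{sizes}, all have norm $O(h^{25/12}\Lambda^{3/2})$.

We conclude that
\[
\tfrac{\ud}{\ud t}\mathbf M(t)=L^{-1}W_t^L(\TT f)+O\big(h^{\frac{25}{12}}\Lambda^{\frac32}+L^{-1}h^{\frac12}+L^{-2}\big).
\]
Integrating in time, and bounding the boundary terms from $F_3$ and $F_4$ by \eqref{sizes}, proves \eqref{ACL}. The last assertion follows from $\|F_2\|_\K\ls h^{1/2}$.
\end{proof}

\section{Saturation of the Collisions}

In this section $L\to\infty$ first, with $h$ and $t$ fixed, and we omit terms that vanish in this limit. We abbreviate $I^t(F):=I_n^t(F^L)$ for $F\in\K_n$. By \eqref{iso}, \eqref{symloc} and dominated convergence, $I^t(F)$ has limiting norm $2\|\Sym F\|_\K$ when $n=2$. By \eqref{hier} and Lemma~\ref{L:loc}, a $C^1$ family $Y(\sigma)\in\K_n$ satisfies
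\begin{equation}\label{moving}
\tfrac{\ud}{\ud\sigma}I^\sigma\big(Y(t-\sigma)\big)=I^\sigma(\ui DY-\dot Y)+\ui\lambda I^\sigma(A_+Y)+O\big(h\max_B\|B^*Y\|_\K\big),
\end{equation}
where $Y$ and $\dot Y$ on the right are evaluated at $t-\sigma$.

\begin{proof}[Proof of Theorem~\ref{T:sat}]
Part (iii) follows by letting $L\to\infty$ in Proposition~\ref{P:ACL}.

\smallskip
\emph{Part (i).} Let $X$ solve $\dot X=\ui D_0X+\ui\lambda\Sym A_+F_1$ with $X(0)=0$. By \eqref{hier} and \eqref{moving}, the derivative of $I^\sigma(F_1)+I^\sigma(X(t-\sigma))$ is $O(h\|X(t-\sigma)\|_\K)$. Integrating over $[0,t]$ gives
\begin{equation}\label{born}
V_\varphi(t)^{\frac12}=2\|X(t)\|_\K+O\Big(ht\sup_{0\le\sigma\le t}\|X(\sigma)\|_\K\Big).
\end{equation}
With $d:=\cos k-\cos k'$, formula \eqref{source} yields
\[
4\|X(t)\|_\K^2=\lambda^2\iint_{\T^2}\int_{-\pi}^\pi|\Phi_P(k)-\Phi_P(k')|^2\,\Big|\int_0^te^{4\ui\sigma d\sin(p/2)}\,\ud\sigma\Big|^2\,\frac{\ud p}{2\pi}\,\frac{\ud k\,\ud k'}{4\pi^2}.
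\]
We have $|\Phi_P(k)-\Phi_P(k')|\ls|d|$, so the $p$-integral is $O(t|d|)$. In particular $\|X(t)\|_\K\ls h\sqrt t$. For $d\ne0$, substitute $p=p'/t$ and use Plancherel's theorem. This shows that the $p$-integral, divided by $t$, converges to $|\Phi_\pi(k)-\Phi_\pi(k')|^2/(2|d|)$ as $t\to\infty$. Since $\Phi_\pi(k)=\varphi^\sharp(\frac\pi2+k)$, dominated convergence gives $4\|X(t)\|_\K^2/(\lambda^2t)\to2\mathcal E(\varphi)$. Part (i) now follows from \eqref{born}.

\smallskip
\emph{Part (ii).} Let $t=s/(2h)$ and fix $R\ge1$. Let $Y_0$ be the restriction of $F_2$ to the fibers $|p|\le2Rh$, so that $\|F_2-Y_0\|_\K\ls(h/R)^{1/2}$. Put
\[
Y(\sigma):=e^{\ui\sigma D}Y_0,\qquad Z(\sigma):=-\lambda(D-\ui h)^{-1}A_+Y(\sigma).
\]
On these fibers, $D$ and $D_0$ have norm $O(Rh)$. Writing $Y=R_0(D_0-\ui h)Y$ and using Lemma~\ref{L:smooth}, we get
\[
\|B^*Y\|_\K+\|Z\|_\K+h^{-1}\|\dot Z\|_\K\ls Rh^{\frac13}\Lambda^{\frac12}\|F_2\|_\K\ls Rh^{\frac56}\Lambda^{\frac12}.
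\]
Apply \eqref{moving} to $Y$ and to $Z$, and use $DZ+\lambda A_+Y=\ui hZ$. The derivative of $I^\sigma(Y(t-\sigma))+I^\sigma(Z(t-\sigma))$ is then $O(Rh^{11/6}\Lambda^{1/2})$. Hence $I^t(Y_0)=I^0(Y(t))+o(h^{1/2})$, and \eqref{ACL} gives
\[
V_\varphi(t)^{\frac12}=2\|Y(t)-Y_0\|_\K+O\big((h/R)^{\frac12}\big)+o(h^{\frac12}).
\]
By Proposition~\ref{P:two}(a),
\[
4\|Y(t)-Y_0\|_\K^2=\frac1{8\pi}\int_{|p|\le2Rh}\big\|[e^{\ui tH_2(P)},\Phi_P]\big\|_{\HS}^2\,\ud p .
\]
Substitute $p=\lambda p'$. Then $tH_2(P)\to\pm s(2p'\cos k+2\Pi)$ and $\Phi_P\to\Phi_\pi$ in operator norm, uniformly for $|p'|\le R$. The commutator converges in Hilbert--Schmidt norm, because it equals
\[
2\ui\lambda\int_0^te^{\ui\sigma H_2(P)}[\Pi,\Phi_P]\,e^{\ui(t-\sigma)H_2(P)}\,\ud\sigma
\]
and $[\Pi,\Phi_P]$ has rank at most two. The sign is immaterial, since $\|[U,\Phi_\pi]\|_{\HS}=\|[U^{-1},\Phi_\pi]\|_{\HS}$ for unitary $U$. Letting $h\to0$ and then $R\to\infty$ proves the stated limit. It is bounded in $s$ by (iii).

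Finally, let $\varphi=\sin\theta$, so that $\Phi_\pi=2\cos k$. The operator $U=e^{\ui s(p\Phi_\pi+2\Pi)}$ satisfies $p[U,\Phi_\pi]=-2[U,\Pi]$. Therefore
\[
\Gamma_\varphi(s)=\frac1\pi\int_\R\frac{1-|\langle1,U1\rangle|^2}{p^2}\,\ud p .
\]
By \eqref{krein} with $\gamma=1/p$, the spectral measure of the constant function consists of an absolutely continuous part and one atom of mass $\kappa=(1+p^2)^{-1/2}$. So $|\langle1,U1\rangle|\to\kappa$ as $s\to\infty$, and $1-|\langle1,U1\rangle|^2\le4(1-\kappa)\ls\min\{1,p^2\}$. Dominated convergence gives $\Gamma_\varphi(s)\to\frac1\pi\int(1+p^2)^{-1}\ud p=1$.
\end{proof}

\section{Convergence of the Fluctuation Field}

It remains to pass from the weak transport equation \eqref{ACL} to its solution.

\begin{proof}[Proof of Theorem~\ref{T:main}]
By invariance of $\mu$ and Parseval's identity,
\begin{equation}\label{cov}
\E\big[W^L_t(f)\overline{W^L_t(g)}\big]=\frac1L\sum_{m\in\Z}\int_\T(f\bar g)\big(\tfrac mL,\theta\big)\,\tfrac{\ud\theta}{2\pi}=\langle f,g\rangle+O\big(L^{-1}\|f\|_\X\|g\|_\X\big).
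\end{equation}
Thus $W_t^L:\X\to L^2(\mu)$ is bounded uniformly in $h$, $L$ and $t$. Also, $e^{\tau\TT}$ is an isometry of $\X$. It therefore suffices to prove \eqref{main1} for $f$ in a dense subspace.

For $R>0$, let $\X_R$ consist of the finite sums of products $\chi\varphi$, where $\varphi$ is a trigonometric polynomial and $\widehat\chi\in C_c^\infty(-R,R)$. The union of these spaces is dense in $\X$. The operator $\TT$ maps $\X_R$ into itself, with norm at most $2R$. For $f\in\X_R$, Proposition~\ref{P:ACL} gives
\[
W_t^L(f)=W_0^L(f)+\frac1L\int_0^tW_s^L(\TT f)\,\ud s+o(1),
\]
uniformly for $t$ in the range \eqref{times}. Apply this identity to $f,\TT f,\dots,\TT^{N-1}f$, for a fixed $N$. Since $|t|\le TL$, we obtain
\[
W_t^L(f)=\sum_{j<N}\frac{(t/L)^j}{j!}\,W_0^L(\TT^jf)+O\Big(\frac{(2RT)^N}{N!}\|f\|_\X\Big)+o(1).
\]
By Taylor's formula, the sum differs from $W_0^L(e^{\frac tL\TT}f)$ by $O((2RT)^N\|f\|_\X/N!)$. Letting $h\to0$ and then $N\to\infty$ proves \eqref{main1}. Combining it with \eqref{cov} proves \eqref{main2}.

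For $L=\lambda^{-2}$, the range \eqref{times} contains $[-TL,TL]$ once $h$ is small. Take $f=\chi(x)\sin\theta$ with $\chi\neq0$, and $g=e^{\tau\TT}f$. Then the left side of \eqref{prediction} converges to $\langle f,f\rangle$. Its right side has strictly smaller modulus, because $\TT$ is skew-adjoint, $\mathcal C\geq0$, and $\mathcal E(\sin)>0$. Hence \eqref{prediction} fails for every $\tau>0$.
\end{proof}

\end{document}
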